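\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\M{{\mathcal M}}
\def\G{{\mathcal G}}
\def\Hi{{\mathcal H}}
\def\Ca{{\mathcal C}}
\def\cc{{\mathsf c}}
\def\sh{{\mathsf s}}
\def\ee{{\mathsf e}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\ka{\kappa}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[KdV below $H^{-1}$]{Global dynamics for the periodic KdV equation below $H^{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

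\begin{abstract}
We construct global KdV dynamics on the circle below $H^{-1}$, the threshold of well-posedness in Sobolev spaces. In the whole range above the scaling regularity $H^{-3/2}$, smooth solutions converge as space-time distributions as soon as their data and the squares of the primitives of their data converge. A formulation in terms of ground states includes the scaling regularity, and fails below it. For Gaussian data of any regularity above $H^{-5/4}$, we obtain almost sure global well-posedness and quasi-invariance of the law. Rougher Gaussian data, suitably damped, generate the white noise solution. The proof relies on a scale invariant space-time estimate, which is deduced from a bound on the KdV frequencies.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}

This paper concerns real-valued solutions of the Korteweg-de Vries equation
\begin{equation}\label{eq:kdv}
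\d_tq+\d_x^3q=6q\d_xq,\qquad x\in\T=\R/\Z.
\end{equation}
We write $[f]=\int_\T f$, $\Pi f=f-[f]$, and $\d_x^{-1}$ for the primitive with zero mean. By Galilean invariance we may assume $[q]=0$, and $H^s_0$ denotes the corresponding Sobolev space.

Following \cite{Bo93,KPV,CKSTT}, Kappeler and Topalov \cite{KT06} proved that \eqref{eq:kdv} defines a continuous global flow on $H^{-1}_0$. Killip and Vi\c san \cite{KV} found another proof, which covers the line. Molinet \cite{Mo} showed that for $s<-1$, the solution map is not continuous from $H^s$ to space-time distributions. The scale invariant space, $H^{-3/2}$, is half a derivative lower. Carles \cite{Ca} recently described the instability by WKB analysis. Data of the form $\eps^{-1}A(x)e^{ix/\eps}+{\rm c.c.}$ go to zero in $H^s$ for $s<-1$, but in a time of order $\eps^2$ they create the non-oscillating term
\begin{equation}\label{eq:carles}
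2|A(x+3t/\eps^2)|^2-2|A(x)|^2,
\end{equation}
which leads to norm inflation with arbitrary loss of regularity.

This raises two questions. Is \eqref{eq:carles} the only obstruction between $H^{-1}$ and the scaling regularity? Do typical data avoid it, as they avoid ill-posedness for supercritical wave equations \cite{BT}? The invariance of white noise \cite{QV,OQV,KMV} does not answer the second question, since white noise belongs to $H^{-1}$.

Below $H^{-1}$, Chapouto, Correia and Ramos \cite{CCR} solve a gauged KdV equation on the line, locally in time, in Fourier-Lebesgue spaces which scale below $H^{-1}$. The other related results concern the modified equation. The corrected Miura map
\begin{equation*}
\M(v)=\d_xv+\Pi(v^2)
\end{equation*}
is a homeomorphism from $H^{k}_0$ onto $H^{k-1}_0$ for every integer $k\ge0$ \cite{KT05}, and it conjugates \eqref{eq:kdv} to
\begin{equation}\label{eq:mkdv}
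\d_tv+\d_x^3v=6\,\Pi(v^2)\,\d_xv.
\end{equation}
Kappeler and Molnar \cite{KM} solved \eqref{eq:mkdv} for $\hat v\in\ell^p$, $2<p<\infty$, locally in time or for small data. On the line, the modified equation is well-posed in $H^\si$ for $\si>-1/2$ \cite{HKV}. Results of this type do not define a KdV solution, because $v^2$ has no meaning below $L^2$. To our knowledge, no KdV dynamics on the circle had been constructed for data outside $H^{-1}$.

\subsection{Main results}

Solutions with data in $H^{-1}_0$ are always those of \cite{KT06}.

\begin{theorem}[Deterministic data]\label{theo:det}
Let $q_j=\M(v_j)$ be solutions of \eqref{eq:kdv} with $q_j(0)\in H_0^{-1}$.
\begin{enumerate}
\item Let $-3/2<s<-1$, and suppose that
\begin{equation*}
q_j(0)\to q_0\ \text{ in }H^s,\qquad \Pi\big((\d_x^{-1}q_j(0))^2\big)\to Z_0\ \text{ in }H^{-2-s}.
\end{equation*}
Then $q_j$ converges in $\mathcal D'(\R\times\T)$, and the limit depends only on $(q_0,Z_0)$. If $q_0\in H^{-1}$, the limit is the solution with datum $q_0+\Pi((\d_x^{-1}q_0)^2)-Z_0$.
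\item Let $-3/2\le s<-1$, and suppose that $v_j(0)\to v_0$ in $H^{s+1}$. Then $v_j$ converges in $C([-T,T];H^{s+1})$ for all $T>0$, and $q_j$ converges in $\mathcal D'(\R\times\T)$. Both limits depend only on $v_0$.
\item If $s<-3/2$, there are smooth solutions such that $v_j(0)$ converges in $H^{s+1}$, while $q_j$ has no limit in $\mathcal D'(\R\times\T)$.
\end{enumerate}
\end{theorem}

For the data in \cite{Ca}, $q_0=0$ and $Z_0=2\Pi|A|^2$. Thus, on times of order one, the first term in \eqref{eq:carles} averages out and the second one evolves under KdV. This example shows that the convergence of $q_j$ cannot in general be uniform in time. Adding such oscillations to smooth data, one also sees that every pair in $H^s_0\times H_0^{-2-s}$ occurs in the first point.

Let $W$ be the white noise with zero mean on $\T$, and set
\begin{equation*}
q_0^\omega=|D|^\alpha W,\qquad D=-i\d_x.
\end{equation*}
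Almost surely, $q_0^\omega\in H^s$ if and only if $s<-\alpha-1/2$. In particular, $q_0^\omega\notin H^{-1}$ when $\alpha\ge1/2$. Let $\chi$ be real, even, bounded and rapidly decreasing, with $|\chi(\xi)-1|\lesssim|\xi|$. This covers even mollifiers, and the projection $P_N$ onto the Fourier modes $|n|\le N$.

\begin{theorem}[Gaussian data]\label{theo:gauss}\
\begin{enumerate}
\item Let $1/2\le\alpha<3/4$. Almost surely, the solutions of \eqref{eq:kdv} with data $\chi(D/N)q_0^\omega$, $N\in\N$, converge in $\mathcal D'(\R\times\T)$. The limit $q$ does not depend on $\chi$, and
\begin{equation*}
q\in C(\R;H^s)\ \text{ for all }s<-\alpha-\tfrac12,\qquad q(0)=q_0^\omega .
\end{equation*}
For every $t$, the laws of $q(t)$ and $q_0^\omega$ are equivalent. The maps $\Sigma(t):q_0^\omega\mapsto q(t)$ satisfy $\Sigma(t+t')=\Sigma(t)\Sigma(t')$ almost surely.
\item Let $\alpha\ge3/4$, and define $\delta_N\to0$ by $\delta_N^{-4}=2\sum_{0<|n|\le N}|2\pi n|^{4\alpha-4}$. The solutions with data $\delta_NP_Nq_0^\omega$ converge in law, as space-time distributions, to the solution with datum $W$.
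\end{enumerate}
\end{theorem}

No counterterm is added to the equation. The value $\alpha=3/4$ corresponds to $H^{-5/4}$, and the second point shows that it is a threshold: the data go to zero and the solutions do not. This behavior under variance blowup was found by Hairer \cite{Ha} for KPZ, and in \cite{LLOT} for BBM. Enlarging the datum by a nonlinear quantity, as in Theorem~\ref{theo:det}, is the basic idea of rough paths \cite{Ly}.

\begin{remark}
As in \cite{KT06,KV}, rough solutions are defined as limits of smooth ones. We make no claim about the line, or about undamped Gaussian data with $\alpha\ge3/4$.
\end{remark}

\subsection{Scheme of the proof}

We work with finite gap solutions, which move linearly on isospectral tori. The function $v$ is the logarithmic derivative of the ground state of $-\d_x^2+q$. We prove that the torus action and the frequencies pass to the limit when $v$ converges in $H^{-1/2}$. This is the strategy of \cite{KT06,KM}, but the gaps may now be much longer than the bands, so the perturbative analysis of these papers does not apply. We obtain the frequencies from a Dirichlet problem for $|D|$ on the union of the gaps.

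The main difficulty is then to pass to the limit in $\Pi(v^2)$. We approximate $v^2$ by conserved densities depending on a spectral parameter $\ka$. An exact identity shows that, after integration in time, their variation in $\ka$ is controlled by a positive quartic term. The same identity, averaged in $x$, expresses the integral of this term through the frequencies. The resulting estimate is in the spirit of interaction Morawetz inequalities (see e.g. \cite{IT}), and it loses no derivative.

For Gaussian data, continuity in time comes from invariant measures. As in \cite{CM,QV}, these are built for $v$ and transported by the Miura map.

\subsection{Organization of the paper}

Section~\ref{sec:ground} treats the convergence of $v_j$. Theorems~\ref{theo:det} and~\ref{theo:gauss} are proved in Sections~\ref{sec:det} and~\ref{sec:gauss}. Two propositions are postponed: the torus action is studied in Appendix~\ref{sec:torus}, and the frequencies in Appendix~\ref{sec:freq}, which also contains the example below the scaling regularity.

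\section{Ground states}\label{sec:ground}

\subsection{Finite gap potentials}\label{sec:fg}

Let $q=\M(v)$ and $m=[v^2]$, and let $h$ be the primitive of $v$ such that $[e^{-2h}]=1$. The operator
\begin{equation*}
L=-\d_x^2+q+m=(\d_x-v)^*(\d_x-v)
\end{equation*}
has ground state $e^h$, with eigenvalue $0$. For $\Psi=e^hF_1$, the equation $L\Psi=\lambda\Psi$ reads
\begin{equation}\label{eq:string}
F_1'=e^{-2h}F_2,\qquad F_2'=-\lambda e^{2h}F_1.
\end{equation}
This is a regular Sturm-Liouville system whenever $e^{\pm2h}\in L^1$. Its transfer matrix $M(x;\lambda)$ from $x$ to $x+1$ is entire in $\lambda$, and locally Lipschitz with respect to $(e^{2h},e^{-2h})\in L^1\times L^1$, uniformly in $x$.

Let $\Delta=\operatorname{tr}M$. The zeros of $\Delta^2-4$ are $0$ and the $(z_n^\pm)^2$, where $0<z_1^-\le z_1^+<z_2^-\le\cdots\to\infty$. Set $g_n=(z_n^-,z_n^+)$, $g_{-n}=-g_n$, and $\G=\bigcup g_n$. Let $y(z)=\operatorname{arccosh}(|\Delta(z^2)|/2)$ on $\G$, and $y=0$ on $\R\setminus\G$. We write $\lambda=z^2$ with $\IM z\ge0$, and
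\begin{equation*}
\Ca f(z)=\frac1\pi\int_\R\frac{f(\zeta)}{\zeta-z}\,d\zeta .
\end{equation*}
On $\R$, $\Ca f=-\Hi f+if$, where $\Hi$ is the Hilbert transform, and $|D|=\d_z\Hi$.

A potential is a finite gap potential if $g_n=\emptyset$ for large $n$. Such potentials are smooth, and dense in $L^2_0$. For them, we use the following classical facts; see \cite{MO,KK} for (a), \cite{KP} for (b) and (c), and \cite{BBEIM} for (d).
\begin{itemize}
\item[(a)] The quasimomentum $p=z+\Ca y$ satisfies $\Delta=2\cos p$. On $\R$, $\RE p$ is nondecreasing, and it equals $\pi n$ on $g_n$. Thus $\Hi y=z-\pi n$ and $|D|y=1$ on $g_n$. Moreover, $\int y=\pi m/2$.
\item[(b)] The diagonal of the kernel of $(L-\lambda)^{-1}$ is
\begin{equation*}
G(x;\lambda)=\frac{e^{2h}M_{12}}{-2i\sin p}=\frac i{2z}\Big(1+\frac{q+m}{2z^2}+O(z^{-4})\Big).
\end{equation*}
For each $x$, $M_{12}(x;z^2)$ has a zero in each interval $[z_n^-,z_n^+]$.
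\item[(c)] Rotating the Birkhoff coordinates defines an action $T_\vartheta$ of $(\R/2\pi\Z)^\N$, which preserves $\Delta$ and $m$. Its generators $\d_n=\d/\d\vartheta_n$ are given by
\begin{equation*}
\d_nq=\frac2\pi\,\d_x\int_{g_n}G(x;z^2)\,d(z^2).
\end{equation*}
The translation by $x_0$ corresponds to $\vartheta_n=2\pi nx_0$, and the KdV flow to $\vartheta_n=t\omega_n$, where the $\omega_n$ are constant on each orbit.
\item[(d)] The normalized Abelian integral of the KdV flow has the form $\Omega=z^3-\frac32mz+\Ca Y$. Here $Y$ is even, it vanishes outside $\G$, and $Y/y$ is smooth on each $\overline{g_n}$. On $g_n$, $\RE\Omega$ is a constant $\Omega_n$. For $\ka>0$, let $\Psi>0$ be the growing Floquet solution at $z=i\ka$, evolved by
\begin{equation}\label{eq:lax}
\d_t\Psi=V\Psi'-\tfrac12V'\Psi,\qquad V=2q-4m+4\lambda.
\end{equation}
Then $\log\Psi+ip(i\ka)x+4i\Omega(i\ka)t$ is bounded on $\R^2$.
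\end{itemize}

\subsection{A priori estimates}\label{sec:apriori}

Let $v\in L^2_0$ and $\ka>0$. With $\Psi$ the positive growing Floquet solution at $\lambda=-\ka^2$, set $f_1=\Psi$ and $f_2=\ka^{-1}(\d_x-v)\Psi$. Then
\begin{equation}\label{eq:dirac}
f_1'=vf_1+\ka f_2,\qquad f_2'=\ka f_1-vf_2,
\end{equation}
and $f_2>0$, since $e^hf_2$ is increasing and vanishes at $-\infty$. Define periodic functions, depending on $\ka$, by
\begin{equation*}
e^{2u}=f_1/f_2,\qquad \cc=\cosh2u,\qquad \sh=\sinh2u,\qquad \ee=\cc-1.
\end{equation*}
Then $\sh^2=2\ee+\ee^2$, and
\begin{equation}\label{eq:riccati}
u'+\ka\sh=v,\qquad \d_x\log\sqrt{f_1f_2}=\ka\cc.
\end{equation}
The Floquet exponent is therefore $\ka+\beta(\ka)$, where $\beta(\ka)=\ka[\ee]$. In particular, $\beta$ is conserved. For finite gap potentials, (a) gives
\begin{equation}\label{eq:beta}
p(i\ka)=i(\ka+\beta),\qquad \beta(\ka)=\frac\ka\pi\int\frac{y(z)}{z^2+\ka^2}\,dz .
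\end{equation}
For smooth solutions, $f_2$ obeys \eqref{eq:lax} with $v$ replaced by $-v$; this is the usual Lax pair for \eqref{eq:mkdv}. Adding the two equations, we find
\begin{equation}\label{eq:flux}
\d_t\log\sqrt{f_1f_2}=\ka(J-4\ka^2),\qquad J=(2v^2-6m)\cc-4\ka^2\ee-2v'\sh,
\end{equation}
hence $\d_t\cc=\d_xJ$.

The next lemma compares $\beta$ with the quadratic quantity
\begin{equation*}
a(\ka)=\sum_{k\in\Z}\min(\ka,k^2/\ka)\,|\hat h(k)|^2.
\end{equation*}
Related estimates can be found in \cite{KVZ,BD}.

\begin{lemma}\label{lem:apriori}
Let $\ka\ge1$. We have
\begin{equation}\label{eq:lower}
\ka\sum_{\ka\le|k|<2\ka}|\hat h(k)|^2\lesssim\beta(\ka)+\beta(\ka)^2 .
\end{equation}
If $\|v\|_{H^{-1/2}}\le R$, then for all $1\le r<\infty$,
\begin{equation}\label{eq:upper}
\ka[\ee^r]\le C(R,r)\,a(\ka),\qquad \big\|\big(\ka G(\cdot;-\ka^2)\big)^{\pm1}\big\|_{L^r}\le C(R,r).
\end{equation}
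\end{lemma}

\begin{proof}
By \eqref{eq:riccati}, $\hat h(k)=\hat u(k)+\ka\hat\sh(k)/(2\pi ik)$. We have $2u^2\le\ee$ and $|\sh|\le\sqrt{2\ee}+\ee$. So $\sh$ is the sum of a function with $L^2$ norm at most $(2\beta/\ka)^{1/2}$ and a function with $L^1$ norm at most $\beta/\ka$. This yields \eqref{eq:lower}.

Let $h_<(x)$ be the mean of $h$ on the interval of length $1/\ka$ centered at $x$, and $h_>=h-h_<$. Then $\ka\|h_>\|_{L^2}^2+\ka^{-1}\|h_<'\|_{L^2}^2\lesssim a(\ka)$. The vector $(e^{-h_>}f_1,e^{h_>}f_2)$ solves a linear system. The symmetric part of its matrix has largest eigenvalue
\begin{equation*}
\sqrt{(h_<')^2+\ka^2\cosh^2 2h_>}\le\ka\cosh2h_>+\frac{(h_<')^2}{2\ka},
\end{equation*}
and the mean of this function bounds $\ka+\beta$. Summing the inequalities $\|f\|_{L^{r}}\lesssim\sqrt r\,\|f\|_{L^2}^{2/r}\|f\|_{H^{1/2}}^{1-2/r}$, $r\ge2$ (see \cite{Oz}), we get $[\cosh(ch_>)-1]\le C(R,c)\|h_>\|_{L^2}^2$ for every $c$. Hence $\beta\lesssim a(\ka)\lesssim1$.

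On an interval $I$ of length $1/\ka$, we have $\ka\int_I\cc\le1+\beta$. This bounds the mean of $u$ on $I$, by Jensen's inequality, and the oscillation of $u-h$ on $I$, by \eqref{eq:riccati}. So $|u-h_>|\lesssim1$. It follows that $\ee^r\lesssim\ee+\cosh(4rh_>)-1$, which gives the first bound in \eqref{eq:upper}. In particular, $e^{\pm2u}$ is bounded in $L^r$.

Finally, $1/G$ is the difference of the logarithmic derivatives of the two Floquet solutions. Thus $1/G(x;-\ka^2)=\ka(e^{-2u(x)}+e^{-2\tilde u(-x)})$, where $\tilde u$ is associated with $h(-x)$, and the second bound follows.
\end{proof}

For $-1/2\le\si<0$, a sum over dyadic values of $\ka$ gives
\begin{equation}\label{eq:sum}
\sum_{\ka\ge K}\ka^{2\si+1}a(\ka)\lesssim\sum_{k\ne0}\min(1,|k|/K)^{2|\si|}\,|k|^{2\si}|\hat v(k)|^2 .
\end{equation}
Given finite gap potentials $q_j=\M(v_j)$, let $\mathcal F$ be the set of all the functions $\M^{-1}(T_\vartheta q_j)$. Since $\beta$ is invariant, Lemma~\ref{lem:apriori} and \eqref{eq:sum} show that \emph{if $(v_j)$ is bounded, or precompact, in $H^\si$, then so is $\mathcal F$.}

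Whenever such a sequence is considered, it is bounded in $H^{-1/2}$, and implicit constants are uniform on $\mathcal F$. If it converges in $H^{-1/2}$, then $o(1)$ denotes a quantity which goes to zero as $\ka\to\infty$, \emph{uniformly on $\mathcal F$}. For instance,
\begin{equation}\label{eq:small}
a(\ka)+\int_\ka^\infty a(k)\frac{dk}k=o(1).
\end{equation}

\subsection{Convergence of the ground states}\label{sec:conv}

If $v_j\rightharpoonup v$ weakly in $H^{-1/2}$, then $e^{\pm2h_j}\to e^{\pm2h}$ in every $L^r$, $r<\infty$. So the functions $\Delta$ and $y$ converge locally uniformly, and each $z_n^\pm$ converges. The following two results are proved in the appendices.

\begin{proposition}\label{prop:torus}
Let $q_j=\M(v_j)$ be finite gap potentials, with $v_j\rightharpoonup v$ in $H^{-1/2}$. Then $\M^{-1}(T_\vartheta q_j)$ converges in $H^{-1}$, uniformly in $\vartheta$. The limit does not depend on $\vartheta_n$ if $g_n(v)=\emptyset$.
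\end{proposition}

\begin{proposition}\label{prop:freq}
Suppose in addition that $v_j\to v$ strongly in $H^{-1/2}$. Then $\omega_n(q_j)$ converges whenever $g_n(v)\ne\emptyset$. Moreover, for every bounded interval $I$, the solutions with data in $\mathcal F$ satisfy
\begin{equation}\label{eq:meanflux}
\int_I[J]\,dt=-12\,|I|\,\ka\beta(\ka)+o(1).
\end{equation}
\end{proposition}

Let $q_j$ be finite gap solutions such that $v_j(0)$ converges in $H^\si$, where $-1/2\le\si<0$. The limit in Proposition~\ref{prop:torus} is continuous in $\vartheta$ for the product topology, being a uniform limit. The two propositions then show that $v_j(t)$ converges in $H^{-1}$, locally uniformly in $t$. Since $\mathcal F$ is precompact in $H^\si$, the convergence holds in $C([-T,T];H^\si)$.

\section{Deterministic data: proof of Theorem~\ref{theo:det}}\label{sec:det}

Until Section~\ref{sec:end}, the $q_j$ are finite gap solutions and $v_j(0)$ converges in $H^{-1/2}$. We prove that $\Pi(v_j^2)$ converges in $\mathcal D'(\R\times\T)$. We omit the index $j$, and a dot denotes $\d_\ka$.

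\subsection{An identity}

\begin{lemma}\label{lem:id}
Let $E=4\ka^2(3\ee+\ee^2)$ and $U=4(v+\ka\sh)\dot u+2\ee$. Then
\begin{equation}\label{eq:id}
\cc\dot J-\dot\cc J=-8\ka\ee^2-\dot E-\d_xU.
\end{equation}
\end{lemma}

\begin{proof}
Since $\cc\dot\sh-\dot\cc\sh=2\dot u$, the definition of $J$ gives
\begin{equation*}
\cc\dot J-\dot\cc J=-8\ka\ee^2-4\d_\ka(\ka^2\ee)-4v'\dot u .
\end{equation*}
Differentiating \eqref{eq:riccati}, we have
\begin{equation}\label{eq:udot}
\dot u'=-\d_\ka(\ka\sh)=-\sh-2\ka\cc\dot u .
\end{equation}
Thus $u'\dot u'=-\frac12\ee'-\ka\sh'\dot u=-(\frac12\ee+\ka\sh\dot u)'+\ka\sh\dot u'$. Using $v=u'+\ka\sh$, we infer
\begin{equation*}
v'\dot u=(v\dot u)'-v\dot u'=\tfrac14U'-2\ka\sh\dot u'=\tfrac14U'+\d_\ka(\ka^2\sh^2).
\end{equation*}
It remains to note that $\ee+\sh^2=3\ee+\ee^2$.
\end{proof}

For a fixed finite gap solution, $u=v/(2\ka)+\cdots$ is analytic in $1/\ka$ near $\ka=\infty$. Hence $E\to6v^2$ and $J\to-6m$ as $\ka\to\infty$. We will show that the convergence of $\Pi E$ is uniform on $\mathcal F$ after integration against a test function.

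\subsection{A change of variable}

Let $\gamma=[\cc]=1+\beta/\ka$, which does not depend on time, and $\nu=\cc/\gamma$. Define $\Theta(t,x,\ka)$ by
\begin{equation*}
\d_x\Theta=\nu,\qquad[\nu\dot\Theta]=0,\qquad\Theta\to x\ \text{ as }\ka\to\infty .
\end{equation*}
The function $\Theta-x$ is periodic. Multiplying \eqref{eq:udot} by $\dot u$ gives $2\ka\|\dot u\|_{L^2}\le\|\sh\|_{L^2}$. So, by \eqref{eq:upper},
\begin{equation}\label{eq:L2}
\|\cc\sh\|_{L^2}^2+\ka^2\|\dot u\|_{L^2}^2\lesssim a/\ka,\qquad[E]\lesssim\ka a .
\end{equation}
Since $\dot\cc=2\sh\dot u$ and $\dot\Theta$ vanishes at some point, it follows that
\begin{equation}\label{eq:Theta}
|\dot\gamma|+\|\dot\Theta\|_{L^\infty}\lesssim\|\dot\cc\|_{L^1}\lesssim a/\ka^2,\qquad\|\Theta-x\|_{L^\infty}\lesssim1/\ka .
\end{equation}
The conservation law $\d_t\cc=\d_xJ$ shows that $\d_t\Theta=J/\gamma-A$ for some function $A(t,\ka)$, and $A\to-6m$ as $\ka\to\infty$.

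Let $\Phi(t,x)$ be smooth and periodic in $x$. In what follows, $\Phi$ and its derivatives $\Phi_t,\Phi_x$ are evaluated at $(t,\Theta)$. Integrating by parts the term which contains $\d_t\nu=\d_x\d_t\Theta$, we find
\begin{equation}\label{eq:main}
\begin{aligned}
\frac d{dt}[\Phi\,\nu\dot\Theta]&=[\Phi_t\,\nu\dot\Theta]+\big[\Phi\,(\nu\,\d_t\dot\Theta-\dot\nu\,\d_t\Theta)\big]\\
&=[\Phi_t\,\nu\dot\Theta]+\big[\Phi\,(\mathcal R-\dot A\nu+A\dot\nu)\big],
\end{aligned}
\end{equation}
where, by Lemma~\ref{lem:id},
\begin{equation*}
\mathcal R=\gamma^{-2}(\cc\dot J-\dot\cc J)=-\gamma^{-2}\big(8\ka\ee^2+\dot E+\d_xU\big).
\end{equation*}

\subsection{A space-time estimate}

Fix a bounded interval $I$, and set
\begin{equation*}
\mathcal N(\ka)=\int_I\int_\ka^\infty k\,\gamma(k)^{-2}\,[\ee(t,\cdot,k)^2]\,dk\,dt .
\end{equation*}

\begin{proposition}\label{prop:L4}
We have $\mathcal N(\ka)=o(1)$.
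\end{proposition}

\begin{proof}
With $\Phi=1$, \eqref{eq:main} reads $\dot A=[\mathcal R]$, that is,
\begin{equation*}
\d_\ka\big(A+\gamma^{-2}[E]\big)=-8\ka\gamma^{-2}[\ee^2]+[E]\,\d_\ka\gamma^{-2}.
\end{equation*}
The last term is $O(a/\ka)$, and $A+\gamma^{-2}[E]$ vanishes at $\ka=\infty$. We integrate in $\ka$ and use \eqref{eq:small}, along with $\ka\beta(\gamma-1)=\beta^2=o(1)$:
\begin{equation}\label{eq:A}
A=-12\ka\beta-4\ka^2\gamma^{-2}[\ee^2]+8\int_\ka^\infty k\gamma^{-2}[\ee^2]\,dk+o(1).
\end{equation}
On the other hand, $A=[J]/\gamma-\d_t[\Theta-x]$. So \eqref{eq:meanflux} and \eqref{eq:Theta} give $\int_IA\,dt=-12|I|\ka\beta+o(1)$. Comparing the two expressions, we obtain
\begin{equation*}
2\mathcal N+\ka\dot{\mathcal N}=o(1).
\end{equation*}
By \eqref{eq:upper}, $|\dot{\mathcal N}|\lesssim1$. Hence $\mathcal N(\ka_0)$ is bounded on $\mathcal F$, for a fixed large $\ka_0$. We conclude by integrating $\d_\ka(\ka^2\mathcal N)=\ka\,o(1)$ from $\ka_0$ to $\ka$.
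\end{proof}

\subsection{Convergence of the square}

Let $\Phi\in C_0^\infty(I\times\T)$ have zero mean in $x$, and consider
\begin{equation*}
\mathcal I(\ka)=\int_I\gamma^{-2}\,[\Phi(t,\Theta)E]\,dt .
\end{equation*}
We have $[\Phi\nu]=0$, and its derivative in $\ka$ gives $[\Phi\dot\nu]=-[\Phi_x\nu\dot\Theta]$. So the integral of \eqref{eq:main} in time is
\begin{equation*}
\int_I[\Phi\mathcal R]\,dt=\int_I\big[(A\Phi_x-\Phi_t)\nu\dot\Theta\big]\,dt .
\end{equation*}
By \eqref{eq:A} and Proposition~\ref{prop:L4}, for large $\ka$, $A$ is the sum of a term $O(\ka a)$ and a term bounded in $L^1(I)$. In view of \eqref{eq:Theta}, the right hand side above is $O(\ka^{-2}+\ka^{-1}\int_Ia\,dt)$.

Next, \eqref{eq:riccati} and \eqref{eq:udot} yield
\begin{equation*}
\cc U=2\d_x(\sh\dot u)+2\sh^2+12\ka\cc\sh\dot u+2\cc\ee .
\end{equation*}
We insert this in $[\Phi\,\d_xU]=-\gamma^{-1}[\Phi_x\cc U]$, and integrate the first term by parts. Then \eqref{eq:upper} and \eqref{eq:L2} give $|[\Phi\,\d_xU]|\lesssim a/\ka$. Finally, \eqref{eq:L2} and \eqref{eq:Theta} give $|[E\,\d_\ka(\gamma^{-2}\Phi)]|\lesssim a/\ka$. Expressing $\dot E$ in terms of $\mathcal R$, we arrive at
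\begin{equation*}
|\dot{\mathcal I}(\ka)|\lesssim|\dot{\mathcal N}(\ka)|+\frac1{\ka^2}+\frac1\ka\int_Ia\,dt .
\end{equation*}
Since $\mathcal N$ is nonincreasing, Proposition~\ref{prop:L4} and \eqref{eq:small} imply $\mathcal I(\infty)-\mathcal I(\ka)=o(1)$. Replacing $\Theta$ by $x$ and $\gamma$ by $1$ in $\mathcal I(\ka)$ costs $O(\sup_Ia)=o(1)$. Therefore
\begin{equation}\label{eq:square}
6\iint\Phi(t,x)\,v^2\,dxdt=\iint\Phi(t,x)\,E(t,x,\ka)\,dxdt+o(1).
\end{equation}

Now fix $\ka$. We have $e^{2u}=\ka e^{2h}F_1/F_2$, where $(F_1,F_2)$ is the Perron eigenvector of the positive matrix $M(x;-\ka^2)$. So $v\mapsto E$ is continuous from $H^{-1/2}$ to $L^1$. By Section~\ref{sec:conv}, the integral on the right of \eqref{eq:square} converges as $j\to\infty$. As the error is uniform in $j$, the left hand side is a Cauchy sequence. Thus $\Pi(v_j^2)$ converges in $\mathcal D'(\R\times\T)$, and so does $q_j$.

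\subsection{End of the proof}\label{sec:end}

For general data in $H^{-1}_0$, the continuity of the flow provides finite gap solutions $\tilde q_j$ such that
\begin{equation*}
\sup_{|t|\le j}\big(\|\tilde v_j-v_j\|_{L^2}+\|\tilde q_j-q_j\|_{H^{-1}}\big)\le1/j .
\end{equation*}
This proves the convergence in the second point of Theorem~\ref{theo:det}. Interlacing two sequences shows that the limits depend only on $v_0$. In particular, \eqref{eq:mkdv} extends to a continuous flow $S(t)$ on $H^\si_0$, for $-1/2\le\si<0$. The third point is proved in Section~\ref{sec:sharp}.

The first point follows from the second one and the next lemma, applied with $\theta=\tau=s+2$. The exponential transform in its proof is the one used in \cite{HL}.

\begin{lemma}\label{lem:data}
Let $1/2<\tau<1$ and $1/2\le\theta\le\tau$. Let $Q_j\in L^2_0$, with $Q_j\to Q$ in $H^{\tau-1}$ and $Z_j=\Pi(Q_j^2)\to Z$ in $H^{-\theta}$. Then $r_j=\M^{-1}(Q_j')-Q_j$ converges in $H^{1-\theta}$. Its limit $r$ depends only on $(Q,Z)$, and
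\begin{equation}\label{eq:r}
r'+\Pi(2Qr+r^2)+Z=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $B_j=\d_x^{-1}Q_j$, which converges to some $B$ in the algebra $H^\tau$. Write the ground state of $-\d_x^2+Q_j'$ as $e^{B_j}f_j$, so that $r_j=f_j'/f_j$. After normalization, $f_j>0$ minimizes
\begin{equation*}
\big[e^{2B_j}\big((f')^2-Z_jf^2\big)\big]\quad\text{under the constraint}\quad[e^{2B_j}f^2]=1.
\end{equation*}
We have $e^{2B_j}Z_j\to e^{2B}Z$ in $H^{-\theta}$, and $\theta<1$. So the $f_j$ are bounded in $H^1$, the minima $\lambda_j$ converge to the minimum $\lambda$ of the limiting problem, and every weak limit point is a strong limit point and a minimizer.

Let $f\ge0$ be a minimizer of the limiting problem, and let $g\in L^2_{\rm loc}$ be a primitive of $e^{2B}(Z+\lambda)$. Then $(f,e^{2B}f'+gf)$ solves a linear system with locally integrable coefficients. At a zero of $f$, the second component must vanish too, since $f$ does not change sign. Hence $f>0$. Applying this to the modulus of any minimizer, we see that the minimizer is unique up to sign. Thus $f_j\to f>0$ in $H^1$.

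The equation $(e^{2B_j}f_j')'=-e^{2B_j}(Z_j+\lambda_j)f_j$ now shows that $r_j$ converges in $H^{1-\theta}$. The triple $(Q_j,Z_j,r_j)$ satisfies \eqref{eq:r}, and we may pass to the limit.
\end{proof}

If $q_0\in H^{-1}$, then $v_0=Q+r\in L^2$, and \eqref{eq:r} gives $\M(v_0)=q_0+\Pi(Q^2)-Z_0$. This is the last assertion of the first point.

\section{Gaussian data: proof of Theorem~\ref{theo:gauss}}\label{sec:gauss}

Until Section~\ref{sec:blowup}, $b=1-\alpha\in(1/4,1/2]$. We fix $-1/4<\si<b-1/2$, and set $\tau=\si+1>3/4$. Let $\mu$ be the law on $H_0^\si$ of $v^\omega=|D|^{-b}W$. It is also the law of $Q^\omega=\d_x^{-1}q_0^\omega$, and its Cameron-Martin space is $H^b_0$.

\subsection{The renormalized square}

Let $\mathcal W$ be the set of all $v\in H^\si_0$ such that $Z^N(v)=\Pi((P_Nv)^2)$ converges in $H^{-1/2}$, and denote the limit by $Z(v)$.

Let $c,\tilde c$ be real, even, bounded Fourier multipliers, with $|c_n-\tilde c_n|\lesssim\min(1,|n|/N)$. Fix $0<\delta<b-1/4$. By Wick's formula, the $k$-th Fourier coefficient of $\Pi((cv^\omega)^2-(\tilde cv^\omega)^2)$ has second moment at most
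\begin{equation*}
CN^{-2\delta}\sum_{n\ne0,k}\big(|n||k-n|\big)^{2\delta-2b}\lesssim N^{-2\delta}|k|^{1-4b+4\delta}.
\end{equation*}
The last exponent is negative. By hypercontractivity, for all $r<\infty$,
\begin{equation}\label{eq:wick}
\big\|Z(cv^\omega)-Z(\tilde cv^\omega)\big\|_{L^r_\omega H^{-1/2}}\lesssim_rN^{-\delta}.
\end{equation}
This holds first for finitely supported multipliers. The Borel-Cantelli lemma then shows that $cv^\omega\in\mathcal W$ almost surely, and \eqref{eq:wick} extends to the general case. In particular, $\mu(\mathcal W)=1$, and $Z(cv^\omega)$ has bounded moments (take $\tilde c=0$ and $N=1$).

Similarly, $Z(\chi(D/N)Q^\omega)\to Z(Q^\omega)$ in $H^{-1/2}$ almost surely. So Theorem~\ref{theo:det} gives the convergence stated in Theorem~\ref{theo:gauss}, with a limit independent of $\chi$. It remains to study this limit.

\subsection{The Miura map on the support of $\mu$}

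\begin{lemma}\label{lem:ramer}
The map $\mathcal T(v)=v+\d_x^{-1}Z(v)$ is a bijection of $\mathcal W$, and the measures $\mathcal T_*\mu$ and $\mu$ are equivalent. Moreover, $\mathcal T^{-1}(Q)=Q+r$, where $r$ is associated with $(Q,Z(Q))$ by Lemma~\ref{lem:data}.
\end{lemma}

\begin{proof}
As $\si+b>0$, the product is continuous from $H^\si\times H^b$ to $H^{-1/2}$. Hence $\mathcal W+H^b_0=\mathcal W$, and
\begin{equation*}
Z(v+f)=Z(v)+\Pi(2vf+f^2),\qquad f\in H^b_0 .
\end{equation*}
Since $H^{1/2}\subset H^b$, $\mathcal T$ maps $\mathcal W$ to itself. For $Q\in\mathcal W$, apply Lemma~\ref{lem:data} to $P_NQ$, with $\theta=1/2$. Then \eqref{eq:r} reads $Z(Q+r)=-r'$, so $\mathcal T(Q+r)=Q$.

Next, suppose that $v=h'\in H^\si_0$ and $f\in H^b_0$ satisfy $f'+\Pi(2vf)=0$. Then $f\in H^{1/2}$ and $(e^{2h}f)'=ce^{2h}$ for some constant $c$. Periodicity gives $c=0$, and $[f]=0$ gives $f=0$. So $I+2\d_x^{-1}\Pi(v\,\cdot)$, the derivative of $\mathcal T$ along $H^b_0$, is injective. Taking for $v$ the half-sum of two preimages of the same point, and for $f$ their difference, we see that $\mathcal T$ is injective too.

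The square of the Hilbert-Schmidt norm of $\d_x^{-1}\Pi(v\,\cdot)$ on $H^b_0$ is controlled by
\begin{equation*}
\sum_{n,k\ne0}|n|^{-2b}|k|^{2b-2}|\hat v(k-n)|^2\lesssim\sum_{l\ne0}|l|^{-2b}\log(2+|l|)\,|\hat v(l)|^2\lesssim\|v\|_{H^\si}^2 .
\end{equation*}
In particular, the derivative of $\mathcal T$ is invertible, by the Fredholm alternative.

We conclude with the Ramer-Kusuoka theorem \cite{Ra,Ku}, which is the following statement. Let $F$ be a measurable map from an abstract Wiener space to its Cameron-Martin space $H$. Assume that for every $v$, the map $f\mapsto F(v+f)$ is differentiable on $H$, with a derivative which is continuous in the Hilbert-Schmidt norm. If $I+F$ is bijective and $I+DF(v)$ is always invertible, then $I+F$ maps the Gaussian measure to an equivalent one. We apply this with $F=\d_x^{-1}Z$ on $\mathcal W$, and $F=0$ elsewhere.
\end{proof}

\subsection{Invariant measures}

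For $\eps>0$, the Gibbs measure $\exp(-\frac\eps2[(v')^2+v^4])\,dv$ on $L^2_0$ is invariant under the defocusing modified KdV equation (\cite{Bo94}; see also \cite{QV,OQV}). It is translation invariant and $m$ is conserved, so it is also invariant under \eqref{eq:mkdv}. We multiply it by conserved quantities in order to approximate $\mu$.

Define $c_b$, $\eps_K$ and $\Lambda_K$ by
\begin{gather*}
c_b\int_0^\infty\frac{\ka^{2b-1}\xi^2}{\xi^2+4\ka^2}\,d\ka=|\xi|^{2b},\qquad\eps_K=\frac{c_b}4\int_K^\infty\ka^{2b-3}d\ka,\\
\Lambda_K(\xi)=\eps_K\xi^2+c_b\int_0^K\frac{\ka^{2b-1}\xi^2}{\xi^2+4\ka^2}\,d\ka .
\end{gather*}
Then $\Lambda_K(\xi)\ge|\xi|^{2b}$, and $\Lambda_K(\xi)\to|\xi|^{2b}$ as $K\to\infty$. So $v_K=\Lambda_K(D)^{-1/2}W$ converges to $v^\omega$ in $H^\si$ almost surely, and $\|v_K\|_{H^\si}\le\|v^\omega\|_{H^\si}$. Let $v_K(t)=S(t)v_K$.

\begin{lemma}\label{lem:transfer}
For every $\eta>0$, there are a constant $C_\eta$ and events $\mathcal A_K$ of probability at least $1-\eta$, $K\in\N$, with the following properties. On $\mathcal A_K$, $\sup_t\|v_K(t)\|_{H^\si}\le C_\eta$. For all $t\in\R$ and all measurable $F\ge0$,
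\begin{equation}\label{eq:transfer}
\E\big(\mathbf 1_{\mathcal A_K}F(v_K(t))\big)\le C_\eta\,\|F(v_K)\|_{L^2_\omega}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal B(v)=\sum\ka^{2\si+1}\beta(\ka)$, where $\ka\ge1$ is dyadic. By Lemma~\ref{lem:apriori} and \eqref{eq:sum}, $\mathcal B$ is bounded on a set if and only if this set is bounded in $H^\si$. Multiply the Gibbs measure with parameter $\eps_K$ by the conserved quantity
\begin{equation*}
\mathbf 1_{\mathcal B\le R}\,\exp\Big(-\frac{c_b}2\int_0^K\ka^{2b-1}\big(m-2\ka\beta(\ka)\big)d\ka\Big).
\end{equation*}
Let $u_1=(\d_x+2\ka)^{-1}v$. The quadratic form $m-4\ka^2[u_1^2]$ has symbol $\xi^2/(\xi^2+4\ka^2)$. Hence, up to a constant, the resulting invariant measure has the following density with respect to the law of $v_K$:
\begin{equation*}
f_K=\mathbf 1_{\mathcal B\le R}\,\exp\Big(-\frac{\eps_K}2[v^4]+R_K\Big),\qquad R_K=c_b\int_0^K\ka^{2b+1}\big([\ee]-2[u_1^2]\big)d\ka .
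\end{equation*}

Suppose that $\mathcal B(v)\le R$, and let $\varrho=\|\d_x^{-1}v\|_{C^\tau}$. With constants depending on $R$,
\begin{equation*}
\|u_1\|_{L^2}\lesssim\ka^{-\tau},\qquad\|u_1\|_{L^\infty}\lesssim\min(\ka^{1/2-\tau},\varrho\ka^{-\tau}).
\end{equation*}
By monotonicity, \eqref{eq:riccati} has only one periodic solution. This equation is equivalent to $u=u_1-\ka(\d_x+2\ka)^{-1}(\sinh2u-2u)$, and $\ka(\d_x+2\ka)^{-1}$ has norm $1/2$ on $L^2$ and on $L^\infty$. For large $\ka$, the contraction principle thus gives
\begin{equation*}
\big|[\ee]-2[u_1^2]\big|\lesssim\|u_1\|_{L^\infty}^2\|u_1\|_{L^2}^2\lesssim\varrho^2\ka^{-4\tau}.
\end{equation*}
On each interval $0<\ka\le\ka_1$, the quantities $\ka^2[\ee]=\ka\beta$ and $\ka^2[u_1^2]$ are bounded, since the Floquet exponent increases with $\ka$. As $2b+1-4\tau<-1$, we obtain, for every $\eps>0$,
\begin{equation*}
|R_K|\le C(R,\eps)+\eps\varrho^2 .
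\end{equation*}

The covariance of $v_K$ is dominated by that of $v^\omega$, and $\tau<b+1/2$. So $\varrho(v_K)$ has Gaussian tails, uniformly in $K$, and $f_K(v_K)$ is bounded in $L^2_\omega$. Moreover,
\begin{equation*}
\eps_K\E[v_K^4]=3\eps_K\Big(\sum_{n\ne0}\Lambda_K(2\pi n)^{-1}\Big)^2\lesssim K^{-2b}\log^2(2K)\lesssim1 .
\end{equation*}
We can therefore choose $R$, and then $c>0$, so that $\mathcal A_K=\{f_K(v_K)\ge c\}$ has probability at least $1-\eta$ for all $K$. By invariance, the left hand side of \eqref{eq:transfer} is at most $c^{-1}\E(f_K(v_K)F(v_K))$, and we apply the Cauchy-Schwarz inequality.
\end{proof}

Let $F$ be continuous on $H^\si$, with $0\le F\le1$. Letting $K\to\infty$ in \eqref{eq:transfer} gives $\int F\circ S(t)\,d\mu\le\eta+C_\eta\|F\|_{L^2(\mu)}$. By regularity of the measures, $S(t)_*\mu$ is absolutely continuous with respect to $\mu$. The same holds for $-t$, so the two measures are equivalent.

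\subsection{Continuity in time}

Let $Z_K(t)=\Pi(v_K(t)^2)$. At $\lambda=0$, \eqref{eq:lax} yields $\d_te^{-2h}=\d_x((2q-4m)e^{-2h})$, that is,
\begin{equation*}
\d_te^{-2h}+\d_x^3e^{-2h}=6\,\d_x\big(\Pi(v^2)e^{-2h}\big).
\end{equation*}
By density, this holds for $v_K$. On $\mathcal A_K$, $h_K(t)$ is bounded in $H^\tau$. Together with \eqref{eq:wick} and \eqref{eq:transfer}, this bounds $\d_te^{-2h_K}$ in $L^r(\mathcal A_K;H^{-3})$ for all $r<\infty$, uniformly in $t$ and $K$. Interpolating with the bound in $H^{3/4}$, we get
\begin{equation*}
\|h_K(t)-h_K(t')\|_{L^r(\mathcal A_K;L^2)}\lesssim|t-t'|^{1/5}.
\end{equation*}
Using \eqref{eq:wick} and \eqref{eq:transfer} again, we also have
\begin{equation}\label{eq:ZN}
\|Z_K(t)-Z^N(v_K(t))\|_{L^r(\mathcal A_K;H^{-1/2})}\lesssim N^{-\delta}.
\end{equation}
Hence, for every $N$,
\begin{equation*}
\|Z_K(t)-Z_K(t')\|_{L^r(\mathcal A_K;H^{-1/2})}\lesssim N^{-\delta}+N^2|t-t'|^{1/5}.
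\end{equation*}
We optimize in $N$, and apply Kolmogorov's criterion with $r$ large. Since $\eta$ is arbitrary, $Z_K$ is bounded in probability in $C^{\delta'}([-T,T];H^{-1/2})$, for some $\delta'>0$ and all $T$.

By Theorem~\ref{theo:det}, $Z_K$ converges almost surely in $\mathcal D'(\R\times\T)$, to a limit $Z_\infty$ which depends only on $v^\omega$. The above bound shows that $Z_\infty\in C(\R;H^{-1/2})$ almost surely. By compactness, the convergence also holds in probability in $C([-T,T];H^{-1})$. Fix $t$, and recall that $S(t)v^\omega\in\mathcal W$ almost surely. Letting $K\to\infty$, and then $N\to\infty$, in \eqref{eq:ZN}, we find $Z_\infty(t)=Z(S(t)v^\omega)$ almost surely.

We have proved that for $\mu$-almost every $v_0$, the limit $q$ in the second point of Theorem~\ref{theo:det} belongs to $C(\R;H^{\si-1})$. For each $t$, it satisfies $q(t)=\d_x\mathcal T(S(t)v_0)$ almost surely. By Lemma~\ref{lem:ramer}, the solution in Theorem~\ref{theo:gauss} corresponds to $v_0=\mathcal T^{-1}(Q^\omega)$, whose law is equivalent to $\mu$. Thus
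\begin{equation*}
\Sigma(t)=\d_x\circ\mathcal T\circ S(t)\circ\mathcal T^{-1}\circ\d_x^{-1}\quad\text{almost surely.}
\end{equation*}
Since $\si-1$ can be taken arbitrarily close to $-\alpha-1/2$, the first point of Theorem~\ref{theo:gauss} follows.

\subsection{The case $\alpha\ge3/4$}\label{sec:blowup}

Let $Q_N=\delta_N\d_x^{-1}P_Nq_0^\omega$, $Z_N=\Pi(Q_N^2)$ and $c_n=\E|\hat Q_N(n)|^2$. We have $2\sum c_n^2=1$ and $\max c_n\to0$, so $Q_N\to0$ in $L^2_\omega H^{-1/3}$. For $k\ne0$,
\begin{equation*}
\E|\hat Z_N(k)|^2=2\sum_nc_nc_{n-k}\le1 .
\end{equation*}
Hence $(Z_N)$ is tight in $H^{-2/3}$. The total variation of $(c_n)$ is $O(\max c_n)$, so the above quantity tends to $1$ for each $k$.

If $\phi$ is smooth with zero mean, then $[\phi Z_N]$ is a centered Gaussian quadratic form. Its variance tends to $[\phi^2]$, and its operator norm is at most $\|\phi\|_{L^\infty}\max c_n\to0$. After diagonalization, the central limit theorem shows that it is asymptotically Gaussian. So $(Q_N,Z_N)$ converges in law to $(0,-W)$ in $H^{-1/3}\times H^{-2/3}$. We conclude by Skorokhod's representation theorem and the first point of Theorem~\ref{theo:det}, with $s=-4/3$.

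\appendix

\section{The action of the isospectral torus}\label{sec:torus}

\subsection{Lax equations}

Let $V$ be periodic, and consider a deformation of $q$, with $m$ fixed, of the form
\begin{equation*}
\d q=\mathcal L_\lambda V:=-\tfrac12V'''+2(q+m-\lambda)V'+q'V .
\end{equation*}
Then $\d\Psi=V\Psi'-\frac12V'\Psi$ preserves the equation $L\Psi=\lambda\Psi$, Floquet multipliers and Wronskians. With $\rho=1/(2G)$, it follows that
\begin{equation}\label{eq:dG}
\d G=VG'-V'G,\qquad\d\rho=(V\rho)',\qquad\text{and }\ \d e^{-2h}=(Ve^{-2h})'\ \text{ if }\lambda=0.
\end{equation}
The KdV flow corresponds to the function $V$ in \eqref{eq:lax}. Since $\mathcal L_\lambda G(\cdot;\lambda')=2(\lambda'-\lambda)G'(\cdot;\lambda')$, the generator $\d_n$ corresponds to
\begin{equation*}
V_n(x;\lambda)=\frac1\pi\int_{g_n}\frac{G(x;\zeta^2)}{\zeta^2-\lambda}\,d(\zeta^2).
\end{equation*}
As a function of $\lambda$, $-8i\Omega G$ is real on the real axis outside the gaps. On the upper side of the $n$-th gap, its imaginary part is $-8\Omega_nG$. At infinity, it equals $2q-4m+4\lambda+O(1/\lambda)$. Cauchy's formula gives
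\begin{equation}\label{eq:cauchy}
2q-4m+4\lambda=\sum_{n\ge1}8\Omega_nV_n-8i\Omega G .
\end{equation}
Applying $\mathcal L_\lambda$, we recover the classical relation $\omega_n=8\Omega_n$ for open gaps.

\subsection{An estimate on the gaps}

As $\RE p$ is nondecreasing, $\IM p(\xi+i\eta)$ is nondecreasing in $\eta$. Let $N\ge1$ and $|\xi|\le N$. The Poisson kernel at $\xi+i\sqrt N$ is $O(N^{3/2}/(\zeta^2+N^2))$. So \eqref{eq:beta} gives
\begin{equation}\label{eq:Imp}
\IM p(\xi+i\eta)\lesssim\sqrt N\,(1+\beta(N))\lesssim\sqrt N,\qquad0\le\eta\le1 .
\end{equation}
It follows that
\begin{equation}\label{eq:y}
\sqrt{(z-z_n^-)(z_n^+-z)}\le y(z)\lesssim\langle z\rangle^{1/2},\qquad z\in g_n .
\end{equation}
The lower bound is the maximum principle, since both functions solve $|D|f=1$ on $g_n$, and $y\ge0$. In particular, the gaps which meet $[0,N]$ are contained in $[0,CN]$.

\begin{lemma}\label{lem:tail}
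For $\ka\ge1$,
\begin{equation*}
\Big\|\int_{\G\cap\R_+}\frac{|zG(\cdot;z^2)|}{z^2+\ka^2}\,dz\Big\|_{L^2(\T)}\lesssim\ka^{-1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $x$ and $N\ge1$. The function $\Gamma(z)=zG(x;z^2)$ maps the upper half-plane to itself, and $\Gamma(iN)=i\Gamma_0$, where $\Gamma_0=NG(x;-N^2)$. By the Schwarz-Pick lemma, $|\Gamma(z)|\lesssim N\Gamma_0/\IM z$ for $|z|\lesssim N$. By Kolmogorov's inequality, the set where $|\Gamma|>t\Gamma_0$ in $[0,N]$ has measure $O(N/t)$.

The function $\Gamma\sin p=\frac i2ze^{2h}M_{12}$ is entire, and its modulus is symmetric with respect to $\R$. By \eqref{eq:Imp}, it is bounded by $\Gamma_0e^{C\sqrt N}/|\IM z|$ for $|z|\lesssim N$ and $|\IM z|\le1$. We use the subharmonicity of the square root of its modulus, and then Cauchy's estimate, to bound its derivative on $[0,CN]$ by $\Gamma_0e^{C\sqrt N}$. It vanishes in each closed gap, and $|\sin p|\ge y$ there. So, on the gaps which meet $[0,N]$, \eqref{eq:y} gives
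\begin{equation}\label{eq:Gamma}
|\Gamma(z)|\le\Gamma_0\,e^{C\sqrt N}\frac{|g_n|}{\sqrt{(z-z_n^-)(z_n^+-z)}} .
\end{equation}
Combining the two bounds on level sets, we find
\begin{equation*}
\int_{\G\cap[0,N]}|\Gamma|\lesssim N\Gamma_0\int_0^\infty\min\Big(1,\frac1t,\frac{e^{2C\sqrt N}}{t^2}\Big)dt\lesssim N^{3/2}\Gamma_0 .
\end{equation*}
By \eqref{eq:upper}, $\Gamma_0$ is bounded in $L^2(\T)$. We divide by $N^2$ and sum over $N=2^k\ka$, $k\ge0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:torus}}

A closed ball of $H_0^{-1/2}$ is compact for the $H^{-1}$ distance. On this ball, the distances
\begin{equation*}
d_0=\|e^{-2h}-e^{-2\tilde h}\|_{H^{-2}},\qquad d_1=\sum_\pm\|e^{\pm2h}-e^{\pm2\tilde h}\|_{L^1}
\end{equation*}
are continuous. So the three distances are uniformly equivalent.

Given $\ka\ge1$, choose $n_0$ such that $z_{n_0}^-(q_j)>\ka$ for large $j$. By Lemma~\ref{lem:tail}, $\sum_{n\ge n_0}|V_n(\cdot;0)|$ is $O(\ka^{-1/2})$ in $L^2$. Integrate \eqref{eq:dG} along a segment of the torus. We see that replacing all the $\vartheta_n$, $n\ge n_0$, by zero moves $\M^{-1}(T_\vartheta q_j)$ by $O(\ka^{-1/2})$ for $d_0$.

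If $n<n_0$ and $g_n(v)=\emptyset$, then \eqref{eq:Gamma} gives $\|V_n(\cdot;0)\|_{L^2}\le C_n|g_n(q_j)|\to0$. These angles may therefore be replaced by zero as well.

There remain finitely many $n$, for which $g_n(v)\ne\emptyset$. From \eqref{eq:string}, $\d_xM_{12}=e^{-2h}(M_{22}-M_{11})$. So (b) and \eqref{eq:dG} give
\begin{equation*}
\d_nh=\frac1{2\pi}\int_{(z_n^-)^2}^{(z_n^+)^2}\frac{M_{11}-M_{22}}{\sqrt{\Delta^2-4}}\,\frac{d\lambda}\lambda,\qquad\sqrt{\Delta^2-4}=-2i\sin p .
\end{equation*}
This is half of a contour integral around the gap. For large $j$, the contour can be chosen independent of $j$, and away from the zeros of $\Delta^2-4$. Let $h$ and $\tilde h$ lie on the tori of $q_j$ and $q_k$, with $j,k$ large. Then $\|\d_nh\|_{L^\infty}\le C_n$ and $\|\d_nh-\d_n\tilde h\|_{L^\infty}\le C_nd_1$. By Gr\"onwall's lemma, the flow of $\d_n$ during a time at most $2\pi$ multiplies $d_1$ by at most a constant. The sequence in Proposition~\ref{prop:torus} is thus Cauchy, uniformly in $\vartheta$. \qed

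\subsection{Fluctuations of the flux}

\begin{lemma}\label{lem:fluct}
For $\ka\ge1$ and any bounded interval $I$,
\begin{equation*}
\int_I[J]\,dt=|I|\big(4\ka^2-4i\Omega(i\ka)/\ka\big)+O(\ka^{-1/2}).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\lambda=-\ka^2$. We have $\log\sqrt{f_1f_2}=\log\Psi-u$. By \eqref{eq:upper}, $[u]$ and $[\log(\ka G)]$ are bounded. Since $\d_x\log(\Psi/\sqrt G)=\rho$, \eqref{eq:lax}, \eqref{eq:dG} and \eqref{eq:cauchy} yield
\begin{equation*}
\d_t\log(\Psi/\sqrt G)=V\rho=\sum_n\omega_nV_n\rho-4i\Omega(i\ka).
\end{equation*}
In view of \eqref{eq:flux}, it suffices to show that the form $\varpi=\sum_n[V_n\rho]\,d\vartheta_n$ has integral $O(\ka^{1/2})$ along any piece of KdV trajectory.

This form is closed. Indeed, for $k\ne n$, \eqref{eq:dG} and the identity
\begin{equation*}
\frac1{\lambda'-\lambda''}\Big(\frac1{\lambda''-\lambda}-\frac1{\lambda'-\lambda}\Big)=\frac1{(\lambda'-\lambda)(\lambda''-\lambda)}
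\end{equation*}
give $\d_kV_n-\d_nV_k=V_kV_n'-V_k'V_n$. Hence $\d_k(V_n\rho)=\d_n(V_k\rho)$.

We may thus write $\varpi=\bar\varpi+d\Xi$ on the finite dimensional torus, where $\bar\varpi$ is the mean of $\varpi$. By Lemma~\ref{lem:tail} and \eqref{eq:upper}, $\sum_n|[V_n\rho]|\lesssim\ka^{1/2}$. Any two points are joined by a segment along which each angle varies by at most $\pi$, so the oscillation of $\Xi$ is $O(\ka^{1/2})$. Finally, by (d), the integral of $\varpi$ along the trajectory is bounded in time. Hence $\bar\varpi$ vanishes in the direction $(\omega_n)$.
\end{proof}

\section{The frequencies}\label{sec:freq}

\subsection{A Dirichlet problem}

Let $w=z^2+\ka^2$. Define an even function $\varphi$, supported in $\overline\G$, and a number $X$, by
\begin{equation*}
Y=3z^2y-6w\varphi,\qquad X=\frac1\pi\int\varphi .
\end{equation*}
For even $f$, we have $\Ca(z^2f)=z^2\Ca f+\frac z\pi\int f$. Since $\int y=\pi m/2$, the quantity $m$, which is not bounded on $\mathcal F$, disappears from $\Omega$:
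\begin{equation}\label{eq:Omega}
\Omega=3z^2p-2z^3-6(w\,\Ca\varphi+Xz).
\end{equation}
Let $d(z)=z-\pi n$ on $g_n$, so that $d=\Hi y$ on $\G$. Differentiating the real part of \eqref{eq:Omega} on the gaps, we get
\begin{equation}\label{eq:phi}
|D|\varphi+\frac{2z}w\Hi\varphi=\frac{zd+X}w\quad\text{on }\G .
\end{equation}
Set
\begin{equation*}
\|f\|^2=\int f\,|D|f,\qquad\ell_1(f)=\int\frac fw,\qquad\ell_2(f)=\int_\G\frac{zd}wf .
\end{equation*}
For even $f$ and $g$, symmetrizing the kernel of $\Hi$ gives
\begin{equation}\label{eq:sym}
\int\frac zw\,(f\Hi g+g\Hi f)=\frac{\ka^2}\pi\ell_1(f)\ell_1(g).
\end{equation}
We test \eqref{eq:phi} against $\varphi$ and against $y$. Using \eqref{eq:sym}, $|D|y=1$ on $\G$, and $\ell_1(y)=\pi\beta/\ka$, we find
\begin{align}
\|\varphi\|^2+\frac{\ka^2}\pi\ell_1(\varphi)^2&=\ell_2(\varphi)+X\ell_1(\varphi),\label{eq:test1}\\
\pi(1-\beta/\ka)X&=2\ell_2(\varphi)-2\ka\beta\,\ell_1(\varphi)+\frac\pi2\beta^2.\label{eq:test2}
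\end{align}

Let $\mathcal V$ be the space of even functions $f\in L^2(\langle z\rangle^{-1/2}dz)$ which vanish outside $\G$ and satisfy $\|f\|<\infty$. Even functions in $C_0^\infty(\G)$ are dense in $\mathcal V$: one cuts off at infinity, and then dilates and mollifies in each of the remaining intervals. For $f\in C_0^\infty(\G)$, we have
\begin{equation*}
\big(y(z)-y(\zeta)\big)\Big(\frac{f^2}y(z)-\frac{f^2}y(\zeta)\Big)\le\big(f(z)-f(\zeta)\big)^2 .
\end{equation*}
Testing $|D|y=1$ against $f^2/y$ thus gives the Hardy inequality
\begin{equation}\label{eq:hardy}
\int\frac{f^2}{\langle z\rangle^{1/2}}\lesssim\int_\G\frac{f^2}y\le\|f\|^2,\qquad f\in\mathcal V .
\end{equation}

Next, $\IM(p-z)^3=3y(\Hi y)^2-y^3$ on $\R$, and this harmonic function equals $-\beta^3\le0$ at $i\ka$. Poisson's formula, \eqref{eq:y} and \eqref{eq:beta} yield
\begin{equation}\label{eq:delta}
3\int\frac{yd^2}{z^2+\ka^2}\le\delta(\ka):=\int\frac{y^3}{z^2+\ka^2}\lesssim\int\frac y{|z|+\ka}\lesssim\int_\ka^\infty\beta(k)\frac{dk}k\lesssim1 .
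\end{equation}
By \eqref{eq:hardy} and the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:ell}
|\ell_1(f)|\lesssim\ka^{-3/2}\|f\|,\qquad|\ell_2(f)|\le\delta(\ka)^{1/2}\|f\|.
\end{equation}
So \eqref{eq:test1} gives $\|\varphi\|\lesssim\delta^{1/2}+\ka^{-3/2}|X|$. For large $\ka$, \eqref{eq:test2} gives $|X|\lesssim(\delta^{1/2}+\ka^{-1/2})\|\varphi\|+\beta^2$. Hence, for $\ka$ large enough, uniformly on $\mathcal F$,
\begin{equation}\label{eq:X}
|X|\lesssim\delta(\ka)+\beta(\ka)^2+\ka^{-1},\qquad\|\varphi\|\lesssim1 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:freq}}

By \eqref{eq:small} and \eqref{eq:delta}, $\delta(\ka)=o(1)$, so $X=o(1)$. From \eqref{eq:Omega},
\begin{equation*}
-4i\Omega(i\ka)=-4\ka^3-12\ka^2\beta-24\ka X,
\end{equation*}
and Lemma~\ref{lem:fluct} yields \eqref{eq:meanflux}.

Now fix a large $\ka$, and let $(\varphi_j,X_j)$ be associated with $q_j$. Below, objects without an index refer to the limit $v$. By \eqref{eq:hardy} and \eqref{eq:X}, any subsequence has a weak limit point $(\varphi,X)\in\mathcal V\times\R$. The Hilbert transform is bounded on $L^2(\langle z\rangle^{-1/2}dz)$, so $(\varphi,X)$ solves \eqref{eq:phi}. The relations \eqref{eq:sym}, \eqref{eq:hardy} and \eqref{eq:ell} remain valid on $\mathcal V$, by density and Fatou's lemma.

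By \eqref{eq:hardy} and \eqref{eq:delta}, the region $|z|>K$ contributes $O(\delta_j(K)^{1/2})$ to $\ell_{2,j}(\varphi_j)$. This is small for large $K$, uniformly in $j$. Thus $(\varphi,X)$ also satisfies \eqref{eq:test2}.

Let $(\bar\varphi,\bar X)$ be the difference of two limit points. Testing the difference of the equations \eqref{eq:phi} against $\bar\varphi$, we obtain
\begin{equation*}
\|\bar\varphi\|^2\le\bar X\ell_1(\bar\varphi)\lesssim\ka^{-3/2}|\bar X|\,\|\bar\varphi\|,
\end{equation*}
while \eqref{eq:test2} gives $|\bar X|\lesssim\|\bar\varphi\|$. As $\ka$ is large, both vanish, and the whole sequence converges weakly. If $g_n(v)\ne\emptyset$, we average the real part of \eqref{eq:Omega} over a compact subinterval of $g_n(v)$. This shows that $\omega_n(q_j)=8\Omega_n(q_j)$ converges. \qed

\subsection{Below the scaling regularity}\label{sec:sharp}

We prove the third point of Theorem~\ref{theo:det}. Let $q_*=\M(v_*)$ be a nonzero finite gap potential. Choose finite gap potentials $q_j=\M(v_j)$ such that
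\begin{equation*}
\|v_j-v_*-\sqrt j\cos(2\pi jx)\|_{L^\infty}\le1/j .
\end{equation*}
Then $v_j\to v_*$ weakly in $H^{-1/2}$, and strongly in $H^{s+1}$ for $s<-3/2$.

For $v=\eps\cos2\pi x$, first order perturbation theory gives $z_1^\pm=\pi\pm\eps/2+O(\eps^2)$. The $z_n^\pm$ are singular values of $\d_x-v$ on $L^2(\R/2\Z)$, so they are $1$-Lipschitz functions of $v\in L^\infty$. By scaling, with $\eps=j^{-1/2}$,
\begin{equation*}
z_j^\pm(q_j)=\pi j\pm\tfrac12\sqrt j+O(1).
\end{equation*}
Fix a large $\ka$, and $\psi\in C_0^\infty(-\frac14,\frac14)$ with $\int t\psi(t)dt\ne0$. We test \eqref{eq:phi} against $\psi_j(z)=\psi((|z|-\pi j)/\sqrt j)$. By \eqref{eq:hardy} and \eqref{eq:X}, the terms containing $\Hi\varphi_j$ and $X_j$ are $O(j^{-1/2})$. Therefore
\begin{equation*}
\int\psi_j\,|D|\varphi_j\to\frac2\pi\int t\psi(t)\,dt\ne0 .
\end{equation*}
Since $\psi_j\rightharpoonup0$ in $\dot H^{1/2}$, no subsequence of $(\varphi_j)$ converges for the norm $\|\cdot\|$.

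Pass to a subsequence such that $(\varphi_j,X_j)\rightharpoonup(\varphi,X)$. The limit solves \eqref{eq:phi} on the gaps of $q_*$. It differs from the pair $(\varphi_*,X_*)$ associated with $q_*$: otherwise \eqref{eq:test2} and \eqref{eq:test1} would give $\|\varphi_j\|\to\|\varphi_*\|$, hence strong convergence. So the function
\begin{equation*}
-6\big(w\,\Ca(\varphi-\varphi_*)+(X-X_*)z\big)
\end{equation*}
is not zero. It has the form $cz+\Ca f$ with $f\in\mathcal V$, and its real part is constant on each gap of $q_*$. Hence $|D|f=c$ on these gaps, so $f=cy_*$. The function is thus $cp_*$, with $c\ne0$.

By \eqref{eq:Omega}, $\omega_n(q_j)\to\omega_n(q_*)+8\pi nc$ for the open gaps of $q_*$. Apply Proposition~\ref{prop:torus} to the sequence $(q_j)$ interlaced with $q_*$. For the solutions of \eqref{eq:mkdv}, we obtain
\begin{equation*}
v_j(t,x)\to v_*(t,x+4ct)\ne v_*(t,x)\quad\text{in }\mathcal D'(\R\times\T).
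\end{equation*}
Now $-v_j$ also solves \eqref{eq:mkdv}, and $\M(v_j)-\M(-v_j)=2\d_xv_j$. So, for at least one choice of the sign, the KdV solutions $\M(\pm v_j)$ do not converge to $\M(\pm v_*)$ in $\mathcal D'(\R\times\T)$. Interlacing them with $\M(\pm v_*)$ gives the required sequence. \qed

\end{document}
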